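\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Closed geodesics of almost every metric]{Closed geodesics of almost every metric:\\ exponential bounds}
\author{Claude}
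\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a closed manifold of dimension $n\ge2$ and an integer $r\ge3$. We prove that almost every $C^r$ Riemannian metric, in the sense of prevalence, has at most $e^{CT}$ closed geodesics of length up to $T$. These geodesics are nondegenerate, and their lengths are distinct, with exponential lower bounds in both cases. This replaces the stretched exponential estimate of Canzani and Galkowski by one of optimal order. For large $r$, combined with their spectral estimate, it gives the remainder $O(\lambda^{n-1}/\log\lambda)$ in the Weyl law of almost every metric.
\end{abstract}

\maketitle

\section{Introduction and statements}\label{intro}

Let $M$ be a closed smooth manifold of dimension $n\ge2$. Given a Riemannian metric $g$, let $\Phi_t$ be its geodesic flow on the unit tangent bundle $SM$, and put
$$\Ncal_g(T):=\#\{\text{closed geodesics of length at most } T\}.$$
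Iterates are counted, while the base point and the orientation are ignored. A closed geodesic $\gamma$, of length $\ell(\gamma)$, is nondegenerate if $1$ is not an eigenvalue of its linearized Poincar\'e map $P_\gamma$. By the bumpy metric theorem of Abraham~\cite{Ab} and Anosov~\cite{An}, all closed geodesics of a Baire generic metric are nondegenerate. Then $\Ncal_g(T)$ is finite for every $T$, but the theorem gives no bound on it.

In negative curvature $\Ncal_g(T)$ grows exponentially~\cite{Ma}, so no general upper bound can be better than $e^{CT}$. The problem studied here is whether a typical metric satisfies such a bound, with no assumption on curvature or topology.

This is the Riemannian case of a classical problem in dynamics. Artin and Mazur~\cite{AM} proved an exponential bound on the number of isolated periodic points for a dense set of maps, and Arnold~\cite{Ar} asked whether exponential bounds hold with probability one. Baire category is the wrong notion here, because superexponential growth is generic in some open sets of diffeomorphisms~\cite{Ka}. Yomdin~\cite{Yo} proved a quantitative Kupka--Smale theorem, and Kaloshin and Hunt~\cite{KH} obtained the bound $\exp(Ck^{1+\delta})$ on the number of points of period $k$ of prevalent diffeomorphisms.

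Geodesic flows need separate arguments, since a change of metric is never local in phase space. The best result we know of is due to Canzani and Galkowski~\cite{CG2}. For a set of $C^r$ metrics that is large in a measure theoretic sense (they call it predominant), they prove
$$\Ncal_g(T)\le \exp(CT^{\Omega}),$$
where $\Omega>1$ depends on $n$ and $r$. The same exponent appears in the Weyl law. Let $E_g(\lambda)$ be the number of eigenvalues of $-\Delta_g$ in $[0,\lambda^2]$ minus $(2\pi)^{-n}\vol(B^n)\vol_g(M)\lambda^n$. For large $r$ they show that, predominantly, $E_g(\lambda)=O(\lambda^{n-1}(\log\lambda)^{-1/\Omega})$.

\medskip

We obtain both estimates with $\Omega=1$. Our notion of a typical metric is the following. Fix a smooth metric $g_*$ and write each $C^r$ metric as $g_*(e^{S}\cdot,\cdot)$, where $S$ belongs to the Banach space of $C^r$ fields of $g_*$-symmetric endomorphisms. A property holds for \emph{almost every} $C^r$ metric if it is prevalent in this space~\cite{HSY}. That is, some compactly supported probability measure gives measure zero to every translate of a Borel set containing all the exceptions. Such a property holds on a dense set.

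\begin{theorem}\label{thm count}
Let $r\ge3$ be an integer. For almost every $C^r$ metric $g$ on $M$ there is $C<\infty$ such that
$$\Ncal_g(T)\le e^{CT}\qquad\text{for all } T>0 .$$
\end{theorem}

This is deduced from an exponential version of the bumpy metric theorem.

\begin{theorem}\label{thm bumpy}
Let $r\ge3$ be an integer. For almost every $C^r$ metric on $M$ there is $C<\infty$ with the following properties.
\begin{enumerate}
\item[(a)] Every closed geodesic $\gamma$ satisfies $\norm{(I-P_\gamma)^{-1}}\le e^{C\ell(\gamma)}$.
\item[(b)] If $1\le t\le T$ and $\delta:=\dist(\Phi_tv,v)\le e^{-CT}$, then $v$ lies within $e^{CT}\delta$ of a closed orbit of length at most $T+1$.
\end{enumerate}
\end{theorem}

Our third result concerns the length spectrum. Dolgopyat and Jakobson~\cite{DJ} showed that Baire generic negatively curved metrics have superexponentially small gaps. Schenck~\cite{Sc} showed that, in finite smoothness, exponentially separated length spectra are dense among negatively curved metrics.

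\begin{theorem}\label{thm gaps}
Let $r\ge3$ be an integer. For almost every $C^r$ metric on $M$ there is $C<\infty$ such that any two distinct closed geodesics $\gamma,\gamma'$ of length at most $T$ satisfy
$$|\ell(\gamma)-\ell(\gamma')|\ge e^{-CT}.$$
\end{theorem}

Together with the spectral estimate of Canzani and Galkowski quoted in Theorem~\ref{thm CG}, the first two theorems give the remainder that B\'erard~\cite{Be} obtained in nonpositive curvature.

\begin{corollary}\label{cor weyl}
If $r$ is a large enough integer, depending on $n$, then almost every $C^r$ metric $g$ on $M$ satisfies $E_g(\lambda)=O(\lambda^{n-1}/\log\lambda)$.
\end{corollary}

Conformal changes are enough for all of these results. We construct one random function $\varphi\in C^r(M)$ such that, for \emph{every} $C^r$ metric $g$, the metric $e^{2\varphi}g$ almost surely has the properties above. This is Theorem~\ref{thm parametric}. Table~\ref{table} compares the available estimates.

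\begin{table}[h]
\begin{tabular}{|c||c|c|}
\hline
Metrics & $\Ncal_g(T)$ & $E_g(\lambda)/\lambda^{n-1}$\\
\hline\hline
Baire generic & finite \cite{Ab,An} & $o(1)$ \cite{DG}\\
\hline
Predominant & $\le\exp(CT^\Omega)$ \cite{CG2} & $O((\log\lambda)^{-1/\Omega})$ \cite{CG2}\\
\hline
Almost all & $\le\exp(CT)$ (Thm.~\ref{thm count}) & $O(1/\log\lambda)$ (Cor.~\ref{cor weyl})\\
\hline
\end{tabular}
\medskip
\caption{Typical metrics on a closed manifold; here $\Omega>1$.}\label{table}
\end{table}

As in~\cite{Yo,KH,CG2}, we eliminate the parameters for which some nearly closed orbit is nearly degenerate. This is possible when the orbit keeps a distance $\rho$ from itself, and it costs a power of $\rho$. An orbit that comes closer to itself is nearly a multiple cover of a shorter one, and the same alternative applies to the shorter orbit. An induction on the length may thus raise $\rho$ to a fixed power about $\log T$ times, which leads to an exponent $\Omega>1$.

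We avoid this induction. Proposition~\ref{prop reduction} shows that, below an exponentially small threshold, a nearly closed orbit approaches itself at a number of scales that is bounded \emph{independently of its length}. The reason is that each scale uses up an eigenvalue of a single matrix. This is a quantitative form of the fact that a periodic orbit has boundedly many virtual periods, which goes back to Shub and Sullivan~\cite{SS} and to Chow, Mallet-Paret and Yorke~\cite{CMY}.

To move eigenvalues away from roots of unity we use twisted boundary conditions, as in Bott~\cite{Bo}, and a parameter along which a Hermitian matrix increases. Excluding parameters by monotonicity is the method of Wegner's estimate~\cite{We}; for positively winding families of $2\times2$ matrices see~\cite{DDGK}.

Section~\ref{deterministic} contains the deterministic part of the proof. Section~\ref{elimination} defines the random conformal factor and carries out the parameter elimination. Section~\ref{proofs} derives the results stated above.

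\section{Nearly closed geodesics}\label{deterministic}

\subsection{Setting}
Let $\Gcal$ be a family of metrics that is bounded in $C^3$ and uniformly positive definite. The constants $c,C>0$ may change from line to line and are uniform over $\Gcal$.

Embed $M$ smoothly in a Euclidean space. Then $TM$ is embedded in some $\R^\nu$, and all distances and norms are Euclidean unless stated otherwise. Extend the geodesic vector field $X$ from a neighborhood of $SM$ in $TM$ to a compactly supported field on $\R^\nu$, with uniform $C^2$ bounds. We still denote its flow by $\Phi_t$.

For $v\in SM$, let $\xi_v\subset T_vSM$ be the contact plane, which consists of the initial conditions of normal Jacobi fields. This plane field is Lipschitz, invariant under the flow, and uniformly transverse to $X$. If $\Phi_tv=v$, the linearized Poincar\'e map is $D\Phi_t|_{\xi_v}$.

Fix $t_0\in(0,1)$ such that every unit speed geodesic satisfies
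\begin{equation}\label{short}
|\gamma(s)-\gamma(0)|\ge c|s|\qquad\text{for } |s|\le4t_0 .
\end{equation}
Throughout, $T$ is large and $K:=e^{C_0T}$, where $C_0\ge1$ is chosen so that
$$\norm{D\Phi_t},\ \norm{D^2\Phi_t}\le K\qquad\text{for } |t|\le3T .$$
Since $T$ is large, constants and fixed powers of $T$ are smaller than $K$.

\begin{definition}\label{def pairs}
Let $v\in SM$ and $\tau\ge4t_0$. The pair $(v,\tau)$ is called
\begin{itemize}
\item \emph{closed} if $\Phi_\tau v=v$;
\item \emph{$\rho$-separated} if $|\Phi_sv-\Phi_{s'}v|\ge\rho$ whenever $s,s'\in[0,\tau]$ and $t_0\le|s-s'|\le\tau-t_0$;
\item \emph{$\kappa$-nondegenerate} if $|D\Phi_\tau W-W|\ge\kappa|W|$ for all $W\in\xi_v$;
\item \emph{$\ep$-resonant} if $|\Phi_\tau v-v|\le\ep$ and $|D\Phi_\tau W-\zeta W|\le\ep$ for some unit vector $W\in\xi_v\otimes\C$ and some root of unity $\zeta$ of order at most $T/t_0$.
\end{itemize}
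\end{definition}

\subsection{Two preliminary estimates}

\begin{lemma}\label{lem closing}
Let $(v,\tau)$ be $\kappa$-nondegenerate, with $\tau\le2T$ and $\kappa\le K^{-1}$.
\begin{enumerate}
\item[(i)] If $\delta:=|\Phi_\tau v-v|\le\kappa^5$, there is a closed pair within $C\kappa^{-2}\delta$ of $(v,\tau)$.
\item[(ii)] If $(v,\tau)$ is closed, $v'\in SM$ and $|v'-v|+|\tau'-\tau|\le\kappa^4$, then
$$\dist(v',\{\Phi_sv\}_{s\in\R})+|\tau'-\tau|\le C\kappa^{-2}\,|\Phi_{\tau'}v'-v'| .$$
\end{enumerate}
Consequently, each metric in $\Gcal$ has at most $\kappa^{-C}$ closed geodesics of length at most $T$ that are represented by $\kappa$-nondegenerate pairs.
\end{lemma}

\begin{proof}
The orthogonal projection $\pi$ onto $T_vSM$ is a chart of $SM$ near $v$, with uniform bounds. For small $z\in\xi_v$, let $\iota(z)\in SM$ be the point near $v$ with $\pi(\iota(z)-v)=z$. Put
$$f(z,s):=\pi\big(\Phi_s\iota(z)-\iota(z)\big).$$
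This is a map between spaces of dimension $2n-1$, with second derivatives bounded by $CK$, and
$$Df(0,\tau)(W,s)=\pi\big(D\Phi_\tau W-W+sX(\Phi_\tau v)\big).$$
The vector $D\Phi_\tau W-W$ has norm at least $\kappa|W|$ and lies within $CK\delta|W|$ of $\xi_v$. The vector $X(\Phi_\tau v)$ lies within $C\delta$ of $X(v)$, which is transverse to $\xi_v$. So if $\delta\le\kappa^5$, the least singular value of $Df(0,\tau)$ is at least $c\kappa$.

On the ball of radius $\kappa^3$ about $(0,\tau)$ the derivative $Df$ varies by at most $C\kappa^2$. By the inverse function theorem, $|f(x)-f(x')|\ge\kappa^2|x-x'|$ on this ball, and its image contains the closed ball of radius $\kappa^5$ about $f(0,\tau)$. Zeros of $f$ are closed pairs, so (i) follows.

For (ii), write $v'=\Phi_s\iota(z)$ with $|s|+|z|\le C\kappa^4$. Then $|f(z,\tau')|\le C|\Phi_{\tau'}v'-v'|$, while $f(0,\tau)=0$, and the same lower bound applies.

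By (ii), $\kappa$-nondegenerate closed pairs that represent distinct closed geodesics are $\kappa^4$ apart in $SM\times[0,T]$. This gives the last assertion.
\end{proof}

The next lemma turns separation in $SM$ into separation in $M$, at one point.

\begin{lemma}\label{lem isolated}
Let $\rho\le K^{-2}$, let $(v,\tau)$ be $\rho$-separated with $\tau\le T$, and let $\gamma$ be the geodesic with initial vector $v$. There is $s_*\in I:=[2t_0,2t_0+\rho^2]$ such that
\begin{equation}\label{isolated}
|\gamma(s)-\gamma(s_*)|\ge\min\{\rho^4,\,c|s-s_*|\}\qquad\text{for all } s\in[0,\tau].
\end{equation}
Suppose also that $\gamma'$ is a geodesic arc of length at most $T$ whose unit tangent vectors, with either orientation, stay at distance at least $\rho$ from $\{\Phi_sv\}_{s\in I}$. Then we may require in addition that $\dist(\gamma(s_*),\gamma')\ge\rho^4$.
\end{lemma}

\begin{proof}
Let $Z$ consist of the arcs $\gamma|_{[0,t_0]}$ and $\gamma|_{[3t_0+\rho^2,\tau]}$, together with $\gamma'$ if it is given. We claim that the unit tangent vectors of $Z$, with either orientation, stay $\rho$ away from $\Phi_sv$ for $s\in I$. Only the reversed vectors of $\gamma$ need a proof. Flow $\Phi_sv$ and the reverse of $\Phi_{s'}v$ for the time $(s'-s)/2$. They become opposite unit vectors at the same point, so their initial distance was at least $c/K\ge\rho$.

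Let $\beta$ be one of the arcs in $Z$. Call $(s,s')$ an \emph{encounter} if $s\in I$ and $|\gamma(s)-\beta(s')|<\rho^4$. At an encounter the Euclidean velocities satisfy $|\dot\gamma(s)\pm\dot\beta(s')|\ge\rho/2$. They are unit vectors for the metric, based at points $\rho^4$ apart, so the lines they span make an angle at least $c\rho$. For $|h|,|h'|\le\rho^2$, Taylor's formula gives
$$|\gamma(s+h)-\beta(s'+h')|\ge c\rho\,(|h|+|h'|)-\rho^4 .$$
Hence the times $s$ of the encounters with a given subarc of length $\rho^2$ form a set of diameter at most $C\rho^3$.

Cut $Z$ into subarcs of length $\rho^2$. By~\eqref{short}, at most $CT$ of them come within $\rho^4$ of $\gamma(I)$. So the times of all encounters have measure at most $CT\rho^3<|I|$. Choose any other $s_*\in I$. The remaining times $s\in[t_0,3t_0+\rho^2]$ are covered by~\eqref{short}.
\end{proof}

\subsection{Reduction to a separated orbit}
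Given $L\ge2$, define the scales
\begin{equation}\label{scales}
\rho_0:=K^{-2\nu-3},\qquad \rho_{j+1}:=\rho_j^L,\qquad \rho_*:=\rho_{2\nu+2}.
\end{equation}
The number of scales does not depend on $T$, so $\rho_*=e^{-C_1T}$ with $C_1$ independent of $T$.

\begin{proposition}\label{prop reduction}
Let $t_0\le t\le T$ and $\delta:=|\Phi_tv-v|\le\rho_*$. There are integers $0\le j\le2\nu$ and $q\ge1$ such that $\tau:=t/q$ satisfies $\tau\ge4t_0$,
$$|\Phi_\tau v-v|\le\rho_{j+1},\qquad\text{and}\qquad (v,\tau)\text{ is $\rho_j^2$-separated.}$$
\end{proposition}

\begin{proof}
By~\eqref{short} we have $t>4t_0$. Define $w\colon\R/t\Z\to SM$ by $w(s):=\Phi_sv$ for $0\le s<t$, and let
$$\Delta(s):=\sup_u|w(u+s)-w(u)| .$$
The function $\Delta$ is even and subadditive. The curve $w$ has a single jump, of size $\delta$, so
\begin{equation}\label{Delta small}
\Delta(s)\le C|s|+\delta\ \text{ for all } s,\qquad \Delta(s)\ge c|s|\ \text{ for } |s|\le4t_0 .
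\end{equation}
Also $|w(u+s')-\Phi_{s'}w(u)|\le K\delta$ for all $u$ and $0\le s'\le t$. Therefore
\begin{equation}\label{Delta point}
\Delta(s)\le K|w(u+s)-w(u)|+2K\delta\qquad\text{for every } u .
\end{equation}

\smallskip
\emph{Step 1: the period at the coarsest scale.}
Let $H_k$ be the subgroup of order $k$ of $\R/t\Z$. Let $\mathcal Q$ be the set of positive integers $k\le t/t_0$ with $\Delta(t/k)\le\rho_0$, and let $m$ be their least common multiple. Since $H_m$ is the sum of the groups $H_k$, $k\in\mathcal Q$, subadditivity gives
\begin{equation}\label{root}
\Delta\le CT^2\rho_0\quad\text{on } H_m .
\end{equation}

We claim that $t/m>4t_0$. Form the least common multiple by adding the elements of $\mathcal Q$ one at a time. If the current value is at most $t/t_0$, the next value $m'$ is at most $(t/t_0)^2$, and so $t/m'\ge t_0^2/T$. As $t/m'\in H_m$, the bounds~\eqref{Delta small} and~\eqref{root} rule out $t/m'\le4t_0$. The claim follows by induction.

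\smallskip
\emph{Step 2: there are at most $\nu$ finer scales.}
For $i,k\in\Z/m\Z$ put
$$w_i:=w(it/m),\qquad U(k):=\max_i|w_{i+k}-w_i|,\qquad B:=D\Phi_{t/m}(v).$$
Here $B$ is a $\nu\times\nu$ matrix. Call an $m$-th root of unity \emph{active} if it lies within $1/K$ of an eigenvalue of $B$. Distinct $m$-th roots of unity are at least $4/m>2/K$ apart, so at most $\nu$ of them are active.

Fix $k$ with $U:=U(k)>\delta/\rho_0$, and let $u_i:=w_{i+k}-w_i$. We have $|w_{i+1}-\Phi_{t/m}w_i|\le\delta$, and $|w_i-v|\le CT^2\rho_0$ by~\eqref{root}. Hence
\begin{equation}\label{linear}
|u_{i+1}-Bu_i|\le CKT^2\rho_0\,|u_i|+2\delta\le K^2\rho_0\,U .
\end{equation}
Note that the error is proportional to $U$, however small $U$ may be.

For $\zeta^m=1$ let $\hat w(\zeta):=\frac1m\sum_i\zeta^{-i}w_i$, and define $\hat u(\zeta)$ in the same way. Then $\hat u(\zeta)=(\zeta^k-1)\hat w(\zeta)$. By Fourier inversion there is $\zeta$ with
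$$U/m\le|\hat u(\zeta)|\le U .$$
By~\eqref{linear}, $|(\zeta-B)\hat u(\zeta)|\le K^2\rho_0U$. So the least singular value of $\zeta-B$ is at most $K^3\rho_0$, and
$$|\det(\zeta-B)|\le K^3\rho_0(2K)^{\nu-1}\le K^{-\nu}.$$
Thus $\zeta$ is active. Since $\hat u(\zeta)\neq0$, we have $4/m\le|\zeta^k-1|\le2$, and therefore
$$\tfrac4m\,|\hat w(\zeta)|\le U(k)\le2m\,|\hat w(\zeta)| .$$

So the values of $U$ exceeding $\delta/\rho_0$ lie in at most $\nu$ intervals, each with ratio of endpoints at most $m^2$. Each of these meets at most two of the $2\nu+1$ intervals $(\rho_{j+1},\rho_j]$, $0\le j\le2\nu$. Moreover $\rho_{2\nu+1}\ge\delta/\rho_0$. We can therefore fix $j\le2\nu$ such that $U$ takes no value in $(\rho_{j+1},\rho_j]$.

Since $U$ is subadditive and $2\rho_{j+1}\le\rho_j$, the set
$$\{k\colon U(k)\le\rho_{j+1}\}=\{k\colon U(k)\le\rho_j\}$$
is a subgroup of $\Z/m\Z$. Let $q$ be its order and $\tau:=t/q$. Then $\tau\ge t/m>4t_0$ and $|\Phi_\tau v-v|\le\rho_{j+1}$. (For $q=1$ the last inequality is the hypothesis on $\delta$.)

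\smallskip
\emph{Step 3: separation.}
Suppose that $(v,\tau)$ is not $\rho_j^2$-separated. By~\eqref{Delta point} there is $s\in[t_0,\tau-t_0]$ with $\Delta(s)\le4K\rho_j^2$. By Dirichlet's theorem we can write $ps=at+e$, with integers $a$ and $1\le p\le t/t_0$, and with $|e|<t_0$. Then $c|e|\le\Delta(e)\le p\Delta(s)$. So $s':=at/p$ satisfies
$$|s-s'|\le C\Delta(s),\qquad \Delta(s')\le K^2\rho_j^2 .$$
The point $s'$ generates a subgroup $H_{p'}$ with $p'\le p$, and $\Delta(t/p')\le p'K^2\rho_j^2\le\rho_0$. Hence $p'\in\mathcal Q$, and $s'=kt/m$ for some integer $k$. As $U(k)\le\Delta(s')\le\rho_j$, the number $s'$ is a multiple of $\tau$. This is impossible, because $s\in[t_0,\tau-t_0]$ and $|s-s'|<t_0$.
\end{proof}

\section{Parameter elimination}\label{elimination}

\subsection{The random conformal factor}
Fix an integer $r\ge3$. Fix finitely many smooth charts of $M$, each with image $\R^n$, such that the preimages of $[-1,1]^n$ cover $M$. Let $\chi\in C^\infty(\R^n)$ be positive on $(-1,1)^n$, zero elsewhere, and invariant under the symmetries of the cube. Let $N$ be the number of monomials of degree at most two in $n$ variables. For $\theta\in\R^N$, let $\psi_\theta$ be the product of $\chi$ and the polynomial with coefficients $\theta$.

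Let $\sigma\in\{2^{-1},2^{-2},\dots\}$. A \emph{cell of size $\sigma$} consists of one of the charts and a point of $\sigma\Z^n\cap[-1,1]^n$. The \emph{cell coordinates} $x$ are the chart coordinates, centered at that point and divided by $\sigma$. The \emph{support} of the cell is the set $\{x\in[-1,1]^n\}$. There are at most $C\sigma^{-n}$ cells of size $\sigma$, their supports have bounded overlap, and their half cubes $\{x\in[-\frac12,\frac12]^n\}$ cover $M$.

Attach to each cell of size $\sigma$ a parameter $\theta$, uniformly distributed in $[-\sigma^{r+1},\sigma^{r+1}]^N$, with all parameters independent. Define
\begin{equation}\label{phi}
\varphi:=\sum_{\text{cells}}\psi_\theta(x).
\end{equation}
The cells of size $\sigma$ contribute $O(\sigma)$ to the $C^r$ norm. So the series converges in $C^r(M)$, uniformly in the parameters, and the law $\Pp$ of $\varphi$ has compact support.

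Now fix a $C^r$ metric $g$. We apply Section~\ref{deterministic} to the family $\Gcal$ of all metrics $e^{2\varphi}g$ obtained in this way. The events below are projections of Borel sets, so they are measurable for the completed measure.

\subsection{The passage through one cell}
Fix a cell of small size $\sigma$ and all parameters except its own parameter $\theta$. Let $g'\in\Gcal$ be the metric obtained for $\theta=0$. In cell coordinates the rescaled metric $\sigma^{-2}e^{2\varphi}g$ equals $e^{2\psi_\theta}h$, where $h=\sigma^{-2}g'$. On $[-10,10]^n$ the metric $h$ is $O(\sigma)$-close in $C^3$ to a constant metric $h_0$, which ranges over a compact set.

Put $d:=n-1$ and write $x=(x_1,y)$ with $y\in\R^d$. For $u=(y_-,y_+)\in[-6,6]^{2d}$, let $\ell_\theta(u)$ be the length of the nearly straight geodesic of $e^{2\psi_\theta}h$ from $(-2,y_-)$ to $(2,y_+)$. Let $\eta_\pm\in\R^d$ be the $y$-components of its unit covectors at the two ends. By the first variation formula,
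\begin{equation}\label{generating}
\nabla\ell_\theta(u)=(-\eta_-,\eta_+).
\end{equation}
The geodesic vector field is $C^2$ jointly in the phase variables and $\theta$, and it is $O(\sigma)$-close in $C^2$ to that of the smooth model $e^{2\psi_\theta}h_0$. By the implicit function theorem, $\ell_\theta(u)$ and $\nabla\ell_\theta(u)$ are $C^2$ functions of $(u,\theta)$. Their $C^2$ distance to the corresponding functions of the model tends to zero with $\sigma$, uniformly.

Let $\Ucal$ be the compact set of $u\in[-5,5]^{2d}$ for which the straight segment from $(-2,y_-)$ to $(2,y_+)$ meets $[-\frac34,\frac34]^n$. Call a subspace $\Lambda\subset\C^{2d}\times\C^{2d}$ \emph{isotropic} if $\langle b,a'\rangle=\langle a,b'\rangle$ for all $(a,b),(a',b')\in\Lambda$, where $\langle\cdot,\cdot\rangle$ is the Hermitian product.

\begin{lemma}\label{lem cell}
Let $\sigma$ and $\ep$ be small. Let $u\in\Ucal$, $p\in\R^{2d}$, $l\in\R$, and let $\Lambda$ be isotropic. Consider the set of $\theta\in[-\sigma,\sigma]^N$ such that $|\nabla\ell_\theta(u)-p|\le\ep$ and at least one of the following holds:
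\begin{enumerate}
\item[(i)] $|b-\nabla^2\ell_\theta(u)\,a|\le\ep$ for some unit vector $(a,b)\in\Lambda$;
\item[(ii)] $|\ell_\theta(u)-l|\le\ep$.
\end{enumerate}
This set has Lebesgue measure at most $C\ep^{2d+1}$, with $C$ independent of $u,p,l,\Lambda$.
\end{lemma}

\begin{proof}
We first compute in the model, at $\theta=0$. Write the segment defined by $u$ as $y=y_u(x_1)$, and let $|u|_0$ be its $h_0$-length. The derivative of the length in the direction $\theta$ is
$$F_\theta(u)=\frac{|u|_0}{4}\int_{-2}^2\psi_\theta(x_1,y_u(x_1))\,dx_1 .$$
A vector $a\in\R^{2d}$ determines an affine map $y_a\colon\R\to\R^d$, linearly in $a$. Fix $u\in\Ucal$. The bilinear form
$$S(a,a'):=\frac{|u|_0}{4}\int_{-2}^2\chi(x_1,y_u(x_1))\;y_a(x_1)\cdot y_{a'}(x_1)\,dx_1$$
is positive definite, uniformly in $u$ and $h_0$. We use three kinds of polynomials of degree at most two.
\begin{itemize}
\item For $\psi_\theta=\chi\,y_a(x_1)\cdot(y-y_u(x_1))$ we get $F_\theta(u)=0$ and $\nabla F_\theta(u)=S(a,\cdot)$. So the linear map $G\colon\theta\mapsto\nabla F_\theta(u)$ has a uniformly bounded right inverse $E$, with $F_{E\alpha}(u)=0$ for all $\alpha$.
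\item For $\psi_e=\chi\,|y-y_u(x_1)|^2$ we get $Ge=0$ and $\nabla^2F_e(u)=2S\ge cI$.
\item For $\psi_\theta=\chi$, the vector $e':=\theta-EG\theta$ satisfies $Ge'=0$ and $F_{e'}(u)\ge c$.
\end{itemize}

Consider (i). Use the linear coordinates $\theta=E\alpha+se+\beta$, where $s\in\R$ and $\beta\in\ker G\cap e^\perp$. On the convex set $[-\sigma,\sigma]^N$, the map
$$(\alpha,s,\beta)\mapsto(\nabla\ell_\theta(u),s,\beta)$$
has derivative $I+o(1)$ as $\sigma\to0$. So it is injective, with Jacobian at least $\frac12$. By Fubini's theorem, it suffices to show that on each fiber where $\nabla\ell_\theta(u)$ and $\beta$ are fixed, the values of $s$ satisfying (i) have measure at most $C\ep$.

Two points $\theta,\theta'$ of a fiber with $s'>s$ satisfy $|\alpha'-\alpha|=o(1)(s'-s)$. Hence $Q_\theta:=\nabla^2\ell_\theta(u)$ satisfies
\begin{equation}\label{monotone}
Q_{\theta'}-Q_\theta\ge c\,(s'-s)\,I .
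\end{equation}
Let $V$ be the projection of $\Lambda$ to the first factor, and let $\pi_V$ be the orthogonal projection onto $V$. By isotropy, the formula $Ra:=\pi_Vb$, for $(a,b)\in\Lambda$, gives a well defined Hermitian operator $R$ on $V$. If (i) holds then $|a|\ge c$, since $Q_\theta$ is bounded. So the Hermitian operator $\pi_VQ_\theta|_V-R$ has an eigenvalue in $[-C\ep,C\ep]$. By~\eqref{monotone}, each of its at most $2d$ ordered eigenvalues increases along the fiber at a rate at least $c$. This gives the bound $C\ep$.

For (ii), repeat the argument with $e'$ in place of $e$. Now $\ell_\theta(u)$ itself increases along the fibers at a rate at least $c$.
\end{proof}

\subsection{Resonances and coincidences of lengths}

\begin{proposition}\label{prop elimination}
There is $A\ge1$ such that, for all large $T$ and all $\rho\le K^{-2}$, each of the following events for the metric $e^{2\varphi}g$ has probability at most $\rho$.
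\begin{enumerate}
\item[(E1)] There is a $\rho$-separated, $\rho^A$-resonant pair $(v,\tau)$ with $\tau\le T$.
\item[(E2)] There are closed pairs $(v,\tau)$ and $(v',\tau')$ with $\tau,\tau'\le T$ such that: the first is $\rho$-separated; the second is $\rho$-nondegenerate; the orbit of $v$ stays at distance at least $\rho$ from the orbit of $v'$ and from its reverse; and $|k\tau-k'\tau'|\le\rho^A$ for some positive integers $k,k'\le T/t_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\ep:=\rho^A$, and let $\sigma$ be the cell size with $\rho^5/2<\sigma\le\rho^5$. Note that $K\le\sigma^{-1}$. In this proof the exponents $C$ do not depend on $A$. We call a quantity \emph{negligible} if it is at most $\sigma^{-C}\ep$. We take $A$ so large that the finitely many negligible quantities below are less than $\sigma^2$.

\smallskip
\emph{Step 1: cutting the geodesic.}
Suppose that (E1) or (E2) occurs, and let $\gamma$ be the geodesic of $v$. Take $s_*$ from Lemma~\ref{lem isolated}, with $\gamma'$ the geodesic of $v'$ in case (E2). Choose a cell of size $\sigma$ whose half cube contains $\gamma(s_*)$. After applying a symmetry of the cube, we may assume that the $x_1$-component of $\dot\gamma(s_*)$ is positive and is the largest in absolute value.

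In cell coordinates, $\gamma$ is nearly straight for $|s-s_*|\le C\sigma$. So it crosses the hyperplanes $x_1=-2$ and $x_1=2$ transversally, at times $s_-<s_*<s_+$. On the forward unit covectors over these hyperplanes we use the canonical coordinates $z=(y,\eta)$ of the rescaled metric. They do not depend on $\theta$, and their $C^2$ distortion relative to $\R^\nu$ is at most $\sigma^{-C}$. Let $z_\pm=(y_\pm,\eta_\pm)$ be the coordinates of the two crossings.

For $0\le s\le3t_0$ we have $|\Phi_{\tau+s}v-\Phi_sv|\le K\ep$. So $\gamma$ crosses $x_1=-2$ again at a time $s_-'$, with coordinates $z_-'=(y_-',\eta_-')$, where $|s_-'-\tau-s_-|$ and $|z_-'-z_-|$ are negligible. Both $u:=(y_-,y_+)$ and $(y_-',y_+)$ belong to $\Ucal$.

Call $\gamma|_{[s_+,s_-']}$ the \emph{outer arc}. By~\eqref{isolated}, and since $\sigma\le\rho^5$, it avoids the support of the cell. It is therefore a geodesic arc of $g'$, a metric that does not depend on $\theta$. Let $B$ be the derivative of the transition map along the outer arc, from $x_1=2$ to $x_1=-2$. It is a real symplectic matrix, determined by the arc and by $g'$, and $\norm B\le\sigma^{-C}$.

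There are at most $\sigma^{-C}$ choices of the cell, the symmetry, and the root $\zeta$ or the integers $k,k'$. Fix them, and condition on all parameters except the parameter $\theta$ of the cell.

\smallskip
\emph{Step 2: classes of outer arcs.}
Consider all outer arcs that arise as above for some value of $\theta$. Sort them according to the cube of side $\ep$ containing $z_+$ and the interval of length $\sigma^2$ containing their length. There are at most $\sigma^{-C}\ep^{-2d}$ classes.

Two arcs in one class are $g'$-geodesics with negligibly different initial vectors. So their orbits stay at a negligible distance. Both cross $x_1=-2$ transversally, at times within $\sigma^2$ of each other, and hence these times differ negligibly. By the $C^2$ bounds on the flow, so do their end points $z_-'$ and their matrices $B$.

Choose one arc in each class. Denote its length by $l^*$ and its matrix by $B^*$, and let $u^*:=(y_-',y_+)\in\Ucal$ and $p^*:=(-\eta_-',\eta_+)$ be formed from its end points. These data do not depend on $\theta$. If the outer arc of $\gamma$ is in this class, then~\eqref{generating} shows that
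\begin{equation}\label{closing condition}
|u-u^*|\quad\text{and}\quad|\nabla\ell_\theta(u^*)-p^*|\quad\text{are negligible.}
\end{equation}

\smallskip
\emph{Step 3: the event \textup{(E1)}.}
Let $W$ be as in Definition~\ref{def pairs}, and put $W(s):=D\Phi_sW$. For $0\le s\le3t_0$ we have $|W(s)|\ge1/K$ and
$$|W(\tau+s)-\zeta W(s)|\le2K\ep .$$
At the times $s_-,s_+,s_-'$, project $W(s)$ along the flow direction to the corresponding section. In the coordinates $z$ this gives vectors $Z_-,Z_+,Z_-'\in\C^{2d}$. Then $Z_-'=BZ_+$, and $|Z_-'-\zeta Z_-|$ is negligible. Since $W(s)$ lies in the complexified contact plane, $\sigma^C\le|Z_+|\le\sigma^{-C}$.

Write $Z_\pm=(a_\pm,b_\pm)$. Differentiating~\eqref{generating} gives
\begin{equation}\label{inner}
(-b_-,b_+)=\nabla^2\ell_\theta(u)\,(a_-,a_+).
\end{equation}
Define a subspace, independent of $\theta$, by
$$\Lambda:=\Big\{\big((\tilde a_-,\tilde a_+),(-\tilde b_-,\tilde b_+)\big)\colon\ (\tilde a_-,\tilde b_-)=\zeta^{-1}B^*(\tilde a_+,\tilde b_+)\Big\}.$$
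As $B^*$ is real symplectic and $|\zeta|=1$, the matrix $\zeta^{-1}B^*$ preserves the form $\langle b,a'\rangle-\langle a,b'\rangle$ on $\C^d\times\C^d$. So $\Lambda$ is isotropic.

The vector $((a_-,a_+),(-b_-,b_+))$ lies at a negligible distance from $\Lambda$, and $\nabla^2\ell_\theta$ is uniformly Lipschitz in $u$. By~\eqref{closing condition} and~\eqref{inner}, $\theta$ therefore belongs to the set of Lemma~\ref{lem cell}, case (i), for the data $u^*,p^*,\Lambda$ and with $\sigma^{-C}\ep$ in place of $\ep$.

The density of $\theta$ is at most $\sigma^{-(r+1)N}$. Summing over the classes and over the choices made in Step~1, we get
$$\Pp(\text{E1})\le\sigma^{-C}\,\ep^{-2d}\,\ep^{2d+1}=\sigma^{-C}\ep .$$
This is at most $\rho$ if $A$ is large.

\smallskip
\emph{Step 4: the event \textup{(E2)}.}
The geodesic $\gamma'$ avoids the support of the cell. So $(v',\tau')$ is also a closed, $\rho$-nondegenerate pair for $g'$. By Lemma~\ref{lem closing}, $\tau'$ belongs to a set of at most $\rho^{-C}$ numbers that does not depend on $\theta$. Fix one of them.

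Since $\gamma$ is closed, $\tau$ is the sum of $\sigma\ell_\theta(u)$ and the length of the outer arc. Hence
$$\big|\ell_\theta(u^*)-\sigma^{-1}(k'\tau'/k-l^*)\big|$$
is negligible. Together with~\eqref{closing condition}, this is case (ii) of Lemma~\ref{lem cell}. Summing as before gives $\Pp(\text{E2})\le\sigma^{-C}\ep\le\rho$.
\end{proof}

\section{Exponential bounds}\label{proofs}

\subsection{The random metric}

\begin{theorem}\label{thm parametric}
Let $r\ge3$ be an integer and let $\varphi$ be the random function~\eqref{phi}. For every $C^r$ metric $g$, the metric $e^{2\varphi}g$ almost surely satisfies the conclusions of Theorems~\ref{thm count}, \ref{thm bumpy} and~\ref{thm gaps}.
\end{theorem}

\begin{proof}
Take $A$ from Proposition~\ref{prop elimination}, and define the scales~\eqref{scales} with $L:=20A$. For each large integer $T$, apply that proposition with $\rho=\rho_j^2$ for $0\le j\le2\nu$, and with $\rho=\rho_*^6$. The resulting probabilities are summable in $T$. By the Borel--Cantelli lemma, almost surely none of these events occurs for $T$ large.

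Fix such a $\varphi$ and such a $T$. It is enough to prove the estimates for these values of $T$, since the others follow after increasing $C$.

\smallskip
\emph{Closing and nondegeneracy.}
Let $t_0\le t\le T$ and $\delta:=|\Phi_tv-v|\le\rho_*$. Take $j$, $q$ and $\tau=t/q$ from Proposition~\ref{prop reduction}, and put $\kappa:=\rho_j^{2A}$. The pair $(v,\tau)$ is $\rho_j^2$-separated, and
$$|\Phi_\tau v-v|\le\rho_{j+1}=\kappa^{10}.$$
Since (E1) does not occur, this pair is not $\kappa$-resonant. So
$$|D\Phi_\tau W-\zeta W|\ge\kappa|W|$$
for all $W\in\xi_v\otimes\C$ and all roots of unity $\zeta$ of order at most $T/t_0$.

Taking $\zeta=1$, Lemma~\ref{lem closing}(i) gives a closed pair $(v_0,\tau_0)$ within $C\kappa^8$ of $(v,\tau)$. Its linearized Poincar\'e map $P$ satisfies $\norm{(P-\zeta)^{-1}}\le2/\kappa$ for the same roots $\zeta$. The identity
$$(P^k-I)^{-1}=\frac1k\sum_{\zeta^k=1}\zeta\,(P-\zeta)^{-1}$$
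then shows that
\begin{equation}\label{iterates}
(v_0,k\tau_0)\ \text{ is $\tfrac\kappa2$-nondegenerate for } 1\le k\le T/t_0 .
\end{equation}
The pair $(v,t)$ lies within $CT\kappa^8$ of $(v_0,q\tau_0)$. By Lemma~\ref{lem closing}(ii),
\begin{equation}\label{shadow}
\dist(v,\{\Phi_sv_0\}_{s\in\R})+|t-q\tau_0|\le C\kappa^{-2}\delta\le\delta/\rho_* .
\end{equation}
As $\rho_*=e^{-C_1T}$, this proves part (b) of Theorem~\ref{thm bumpy}.

Now let $\delta=0$. By~\eqref{shadow}, $(v,t)$ represents the $q$-th iterate of the closed geodesic of $(v_0,\tau_0)$. In particular $(v,\tau)$ is closed, so we may take $(v_0,\tau_0)=(v,\tau)$. By~\eqref{iterates}, every closed pair of length at most $T$ is thus $\rho_*$-nondegenerate. Taking $T=\lceil\ell(\gamma)\rceil$ proves part (a). The last assertion of Lemma~\ref{lem closing} gives $\Ncal(T)\le\rho_*^{-C}$, which is the bound of Theorem~\ref{thm count}.

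We also note that if $(v,t)$ is closed and primitive, then $q=1$. So every primitive closed pair of length at most $T$ is $\rho_*$-separated.

\smallskip
\emph{Gaps between lengths.}
Two different iterates of one primitive geodesic have lengths at least $t_0$ apart. So let $(v,\tau)$ and $(v',\tau')$ represent distinct primitive closed geodesics, with $\tau,\tau'\le T$ and with arbitrary base points and orientations. Put $\rho:=\rho_*^6$. We claim that $|v-v'|\ge\rho$.

Otherwise $|\Phi_{\tau'}v-v|\le2K\rho<\rho_*$. Write $\tau'=k\tau+s$ with $|s|\le\tau/2$. Since $(v,\tau)$ is $\rho_*$-separated, $|s|<t_0$. Hence $1\le k\le T/t_0$, and $|s|\le CK\rho$ by~\eqref{short}. The pair $(v,k\tau)$ is $\rho_*$-nondegenerate by~\eqref{iterates}. So Lemma~\ref{lem closing}(ii) places $v'$ on the orbit of $v$, a contradiction.

The two pairs therefore satisfy the first three conditions of (E2). As this event does not occur,
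$$|k\tau-k'\tau'|>\rho^A=e^{-6AC_1T}$$
for all positive integers $k,k'\le T/t_0$. This is the bound of Theorem~\ref{thm gaps}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm count}, \ref{thm bumpy} and~\ref{thm gaps}]
In the parametrization $g=g_*(e^S\cdot,\cdot)$, the metric $e^{2\varphi}g$ corresponds to $S+2\varphi\,\mathrm{Id}$. The law of $2\varphi\,\mathrm{Id}$ is compactly supported and does not depend on $S$. For fixed $C$, the metrics that violate one of the conclusions form the projection of an $F_\sigma$ set along a $\sigma$-compact factor. So the exceptional set is Borel. By Theorem~\ref{thm parametric}, each of its translates has measure zero.
\end{proof}

\subsection{The Weyl law}
For $R>0$ and $T\ge1$, let $\mathcal P(R,T)$ be the set of $v\in SM$ such that $\Phi_t(B(v,R))$ meets $B(v,R)$ for some $1\le|t|\le T$. We use the following result.

\begin{theorem}[Canzani--Galkowski]\label{thm CG}
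There is $r_0=r_0(n)$ with the following property. Let $g$ be a metric of class $C^{r_0}$ on $M$. Suppose that for some $a>0$ the $R$-neighborhood of $\mathcal P(R,a\log\frac1R)$ has Liouville measure $O(1/\log\frac1R)$ as $R\to0$. Then $E_g(\lambda)=O(\lambda^{n-1}/\log\lambda)$.
\end{theorem}

This is the logarithmic case of the remainder estimate of~\cite{CG1}. That estimate is stated there for smooth metrics, and it is applied to metrics of large finite smoothness in~\cite{CG2}. We quote the finitely smooth form without proof. Only Corollary~\ref{cor weyl} depends on it.

\begin{proof}[Proof of Corollary~\ref{cor weyl}]
Let $g$ satisfy the conclusions of Theorems~\ref{thm count} and~\ref{thm bumpy}, and let $T:=a\log\frac1R$. Let $v$ be in the $R$-neighborhood of $\mathcal P(R,T)$. Then $v$ or its reverse returns within $e^{CT}R$ of itself at some time in $[1,T]$. If $a$ is small, Theorem~\ref{thm bumpy}(b) applies. It places $v$ within $e^{CT}R$ of a closed orbit of length at most $T+1$.

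There are at most $e^{CT}$ such orbits, and $\dim SM=2n-1$. So the neighborhood has measure at most $e^{CT}R^{2n-2}$, which is at most $R$ if $a$ is small. Theorem~\ref{thm CG} concludes the proof.
\end{proof}

\begin{remark}
The finiteness of $r$ is used in the bound $\sigma^{-(r+1)N}$ on the density of the parameters, and our constants grow with $r$. We make no claim about prevalence in the space of $C^\infty$ metrics.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ab} R. Abraham, \emph{Bumpy metrics}, Global Analysis, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970.

\bibitem{An} D. V. Anosov, \emph{On generic properties of closed geodesics}, Math. USSR-Izv. \textbf{21} (1983).

\bibitem{Ar} V. I. Arnold, \emph{Arnold's problems}, Springer, 2004.

\bibitem{AM} M. Artin and B. Mazur, \emph{On periodic points}, Ann. of Math. \textbf{81} (1965).

\bibitem{Be} P. B\'erard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math. Z. \textbf{155} (1977).

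\bibitem{Bo} R. Bott, \emph{On the iteration of closed geodesics and the Sturm intersection theory}, Comm. Pure Appl. Math. \textbf{9} (1956).

\bibitem{CG1} Y. Canzani and J. Galkowski, \emph{Weyl remainders: an application of geodesic beams}, Invent. Math. \textbf{232} (2023).

\bibitem{CG2} Y. Canzani and J. Galkowski, \emph{Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant}, arXiv:2204.11921.

\bibitem{CMY} S.-N. Chow, J. Mallet-Paret and J. A. Yorke, \emph{A periodic orbit index which is a bifurcation invariant}, Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem{DJ} D. Dolgopyat and D. Jakobson, \emph{On small gaps in the length spectrum}, J. Mod. Dyn. \textbf{10} (2016).

\bibitem{DDGK} P. Duarte, M. Dur\~aes, T. Graxinha and S. Klein, \emph{Random 2D linear cocycles II: statistical properties}, arXiv preprint, 2025.

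\bibitem{DG} J. J. Duistermaat and V. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. \textbf{29} (1975).

\bibitem{HSY} B. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. \textbf{27} (1992).

\bibitem{Ka} V. Kaloshin, \emph{Generic diffeomorphisms with superexponential growth of number of periodic orbits}, Comm. Math. Phys. \textbf{211} (2000).

\bibitem{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. \textbf{165} (2007).

\bibitem{Ma} G. A. Margulis, \emph{Applications of ergodic theory to the investigation of manifolds of negative curvature}, Funct. Anal. Appl. \textbf{3} (1969).

\bibitem{Sc} E. Schenck, \emph{Exponential gaps in the length spectrum}, J. Mod. Dyn. \textbf{16} (2020).

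\bibitem{SS} M. Shub and D. Sullivan, \emph{A remark on the Lefschetz fixed point formula for differentiable maps}, Topology \textbf{13} (1974).

\bibitem{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B \textbf{44} (1981).

\bibitem{Yo} Y. Yomdin, \emph{A quantitative version of the Kupka--Smale theorem}, Ergodic Theory Dynam. Systems \textbf{5} (1985).

\end{thebibliography}

\end{document}
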